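# The conjugacy growth functions of elementary amenable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hull proved that a virtually polycyclic group is either virtually nilpotent or has exponential conjugacy growth. Breuillard and Cornulier proved the same for virtually solvable groups, and asked what happens for elementary amenable groups. We determine all conjugacy growth functions of infinite finitely generated elementary amenable groups. Up to equivalence, they are exactly the non-decreasing functions between $n$ and $2^n$, and each is realised by a group of exponential growth. This answers the question of Breuillard and Cornulier and disproves both parts of a conjecture of Guba and Sapir. We also show that the dichotomy does extend to groups having an ascending normal series with FC factors.

## 1. Introduction

For a group $G$ with a finite generating set, let $c_G(n)$ be the number of conjugacy classes meeting the ball of radius $n$. Write $f\preceq g$ if $f(n)\le Cg(Cn)$ for some $C$ and all $n\geq1$. Write $f\sim g$ if $f\preceq g\preceq f$.

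### Previous results

Guba and Sapir [GS, Conjecture 2.1] conjectured that:

* every amenable group of exponential growth has exponential conjugacy growth;
* every amenable group of polynomial conjugacy growth is virtually nilpotent.

Hull [Hu] proved the dichotomy "virtually nilpotent or $c_G\sim2^n$" for virtually polycyclic groups. Breuillard and Cornulier [BC] proved it for virtually solvable groups. Breuillard, Cornulier, Lubotzky and Meiri [BCLM] proved it for linear groups.

Chou [Ch] showed that a finitely generated elementary amenable group is virtually nilpotent or has exponential growth. Problem 1.3 of [BC] asks whether the same holds for conjugacy growth. The first Guba–Sapir statement is still quoted as a conjecture in [EEL].

In the other direction, Hull and Osin [HO] realised every non-decreasing $f\preceq 2^n$ as a conjugacy growth function. Their method is small cancellation over relatively hyperbolic groups, and it does not provide amenable examples.

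### New results

Let $U$ be Hall's universal group [Ha2]. It is the unique countable locally finite group that contains every finite group and in which every isomorphism between finite subgroups is induced by conjugation.

**Theorem A.** *Let $\psi:\mathbb N\to\mathbb N$ be non-decreasing and unbounded. There is a 3-generated elementary amenable group $G=U\rtimes\mathbb Z$ of exponential growth such that:*

1. *two elements are conjugate if and only if they have the same order and the same image in $\mathbb Z$;*
2. *$2n<c_G(n)\le 2n+\psi(n)$ for all large $n$.*

Thus both Guba–Sapir statements are false, and [BC, Problem 1.3] has a negative answer. Our main theorem gives the complete classification.

**Theorem B.** *For a non-decreasing $f:\mathbb N\to\mathbb N$ the following are equivalent.*

1. *$f\sim c_G$ for some infinite finitely generated elementary amenable group $G$.*
2. *$n\preceq f\preceq 2^n$.*
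3. *$f\sim c_G$ for some 5-generated group $G=(U\times U)\rtimes\mathbb Z$ of exponential growth.*

As a complement, we extend the dichotomy of [Hu] and [BC] beyond virtually solvable groups. This proof uses [BC]. An *FC-group* is a group whose conjugacy classes are finite, for example an abelian group or a direct sum of finite groups.

**Theorem C.** *Let $G$ be a finitely generated group with an ascending, possibly transfinite, series of normal subgroups whose factors are FC-groups. Then $G$ is virtually nilpotent or $c_G\sim 2^n$.*

### Method

As in [HO], we construct limits of groups in which more and more elements are conjugate. Our approximating groups, however, are groups of almost periodic functions from $\mathbb Z$ to a finite group, extended by the shift. In the limit, the only conjugacy invariants left are the image in $\mathbb Z$ and the orders of elements. We control the number of orders at every scale.

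The use of commutators of widely spaced generators goes back to Hall [Ha1] and to B. H. and H. Neumann [NN]. A different limit construction of (locally finite)-by-cyclic groups appears in [OOS].

Throughout, $[x,y]=xyx^{-1}y^{-1}$, and $\tau(k)$ is the number of divisors of $k$. Intervals are intervals of integers.

## 2. Configurations and models

In the free group on $a,b,t$, put $a_i=t^iat^{-i}$ and $b_i=t^ibt^{-i}$. These elements freely generate a normal subgroup $F$, whose elements we call *words*. Let $\varphi\in\operatorname{Aut}F$ be conjugation by $t$, and let $F_I=\langle a_i,b_i:i\in I\rangle$.

A word has *width at most $n$* if it lies in some $F_{[k,k+n]}$. The *length* of a word is its length in $a,b,t$. A word of length at most $n$ has width at most $n$.

Two quotients of $F$ *agree up to width $n$* if the same words of width at most $n$ are trivial in both. Each such word then has the same order in both quotients.

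A *configuration* in a finite group $\Lambda$ is a homomorphism $\xi:F\to\Lambda$. We identify it with the sequence $\xi_i=(\xi(a_i),\xi(b_i))$, $i\in\mathbb Z$. Its *shifts* are the maps $\xi\varphi^k$. A *perturbation* of $\xi$ is a configuration differing from $\xi$ at finitely many indices. For $w\in F$ define
$$w^\xi:\mathbb Z\to\Lambda,\qquad w^\xi(k)=\xi\varphi^k(w).$$
For finitely many configurations $\xi,\xi',\dots$, let $N(\xi,\xi',\dots)$ be the image of $F$ under $w\mapsto(w^\xi,w^{\xi'},\dots)$. It is locally finite, being a subgroup of a Cartesian power of a finite group. The automorphism $\varphi$ acts on it by shifting.

**Definition.** A *model* is a tuple $\mathcal M=(\Lambda,p,\pi,\alpha,\beta)$ satisfying the following conditions.

* **(M1)** $\Lambda$ is a non-trivial finite perfect group with trivial centre.
* **(M2)** $\pi$ is a $p$-periodic configuration in $\Lambda$, and $\alpha,\beta$ are perturbations of $\pi$.
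* **(M3)** $N(\alpha,\beta)$ consists of *all* pairs of functions $\mathbb Z\to\Lambda$ that coincide, outside a finite set, with one and the same $p$-periodic function.
* **(M4)** $\alpha(b_i)=\pi(b_i)$ for all $i$. The elements $\beta(b_i)$ generate an elementary abelian 2-group, and $\{\beta(b_i)\pi(b_i)^{-1}:i\in\mathbb Z\}=\{1,\zeta\}$ for an involution $\zeta$.

The *group* of the model is $N(\alpha,\beta)$, and its *exponent* is the exponent of $\Lambda$. The periodic function associated with $(w^\alpha,w^\beta)$ is $w^\pi$. So $N(\pi)$ is a quotient of $N(\alpha,\beta)$.

The next lemma is our criterion for (M3). Suppose that $\Lambda$ has a unique maximal normal subgroup, and let a bar denote reduction modulo it. Put
$$\Delta_p(\xi)=\{i:\bar\xi_i\ne\bar\xi_{i+p}\}.$$
This set depends only on $\ker\bar\xi$. Shifting $\xi$ translates it.

**Lemma 1.** *Let $\Lambda$ be a finite perfect group with a unique maximal normal subgroup. Assume (M2), and suppose that:*

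1. *$\pi$ is surjective, and the maps $\bar\pi\varphi^k$, $0\le k<p$, have distinct kernels;*
2. *$\bar\alpha\neq\bar\pi$, but $\alpha(b_i)=\pi(b_i)$ for all $i$;*
3. *$\bar\beta(b_i)\ne\bar\pi(b_i)$ for some $i$.*

*Then (M3) holds.*

*Proof.* Call the maps $\pi\varphi^k$ ($0\le k<p$) and $\alpha\varphi^k,\beta\varphi^k$ ($k\in\mathbb Z$) *sites*. All of them are surjective.

Their reductions have pairwise distinct kernels. Indeed, $\Delta_p(\pi)$ is empty, whereas $\Delta_p(\alpha)$ and $\Delta_p(\beta)$ are finite and non-empty. Moreover, every shift of $\bar\alpha$ kills all the words $b_i^{-1}b_{i+p}$, and no shift of $\bar\beta$ does.

Let $R_1,\dots,R_k$ be the kernels of distinct sites. Each lies in a unique maximal normal subgroup of $F$, and these maximal subgroups are distinct. Hence $R_iR_j=F$ for $i\neq j$. Since $\Lambda$ is perfect, the iterated commutator of the $R_j$ with $j\ne i$ maps onto $F/R_i$. Therefore the values of a word at finitely many sites can be prescribed arbitrarily.

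Fix a site $\xi$ that is a shift of $\alpha$ or $\beta$, and let $\lambda,\mu\in\Lambda$. Choose $w_1$ with $\xi(w_1)=\lambda$ and $w_1^\pi=1$. This word is non-trivial at only finitely many sites. Choose $w_2$ with $\xi(w_2)=\mu$ that is trivial at all the others among them. Then $[w_1,w_2]$ has value $[\lambda,\mu]$ at $\xi$ and is trivial elsewhere.

It follows that $N(\alpha,\beta)$ contains all finitely supported pairs. Since $w^\pi$ can also be prescribed, (M3) holds. ∎

**An initial model.** Take $\Lambda=\operatorname{Alt}(5)$, $p=1$ and $\pi_i=((12345),(12)(34))$. Obtain $\alpha$ from $\pi$ by changing the value of $a_0$ to $1$. Obtain $\beta$ from $\pi$ by changing the value of $b_0$ to $1$. By Lemma 1 this is a model.

## 3. A lemma on wreath products

We use Jordan's theorem on minimal degree (see [DM, §3.3]): for each $k$, a primitive permutation group of sufficiently large finite degree that has a non-identity element moving at most $k$ points contains the alternating group.

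Let $\bar L$ be a non-trivial finite perfect group. Let $\Omega$ be a disjoint union of copies of the left regular $\bar L$-set. We take the number of copies to be even, at least four, and large enough for Jordan's theorem with $k=2|\bar L|$. Thus $\Omega$ depends only on $\bar L$.

Now let $L$ be any finite perfect group with trivial centre, with a surjection $L\to\bar L$. Let $\sigma:L\to\operatorname{Alt}(\Omega)$ be the resulting action. Put
$$\Lambda'=L^\Omega\rtimes\operatorname{Alt}(\Omega)\ \trianglelefteq\ L^\Omega\rtimes \operatorname{Sym}(\Omega).$$
Define an embedding $\iota:L\to\Lambda'$ by $\iota(l)=((l)_{\omega\in\Omega},\sigma(l))$. Call a subgroup of $L$ *semiregular* if it injects into $\bar L$. Such a subgroup acts freely on $\Omega$.

**Lemma 2.**

1. *$\Lambda'$ is perfect with trivial centre, and $L^\Omega$ is its unique maximal normal subgroup.*
2. *If $K_1,K_2\le L$ are semiregular, every isomorphism $\iota(K_1)\to\iota(K_2)$ is induced by conjugation in $\Lambda'$.*
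3. *Let $L_0<L_1$ be semiregular, and suppose that $L_0$ contains no non-trivial normal subgroup of $L_1$. Let $C$ be the centraliser of $\iota(L_0)$ in $L^\Omega\rtimes\operatorname{Sym}(\Omega)$. Then the $C$-conjugates of $\iota(L_1)$ generate $\Lambda'$.*

*Proof.* (1) Suppose that a normal subgroup contains an element $g$ moving $\omega\in\Omega$. It contains $[[l,g],l']=[l,l']$ for all $l,l'$ in the factor $L$ at $\omega$. So it contains that factor, hence $L^\Omega$, hence all of $\Lambda'$. The other assertions follow because $L$ is perfect and centreless.

For (2) and (3), let $K$ be semiregular and choose $f\in L^\Omega$ with $f(k\omega)=kf(\omega)$ for $k\in K$. Then
$$f^{-1}\iota(k)f=\sigma(k)\qquad(k\in K).\tag{1}$$

(2) Given an isomorphism $\chi:K_1\to K_2$, there is a permutation $s$ of $\bar L$ with $s(kx)=\chi(k)s(x)$, because both actions are free. Apply $s$ on every copy of $\bar L$ in $\Omega$. This gives an even permutation conjugating $\sigma(k)$ to $\sigma(\chi(k))$. Now use (1).

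(3) By (1) for $K=L_1$, we may replace $\iota$ by $\sigma$. Let $J$ be the subgroup generated by the conjugates; it is normalised by $C$. Put $C_0=C\cap\operatorname{Sym}(\Omega)$. This group is transitive on $\Omega$, and on ordered pairs of points in different $L_0$-orbits.

We claim that $\langle C_0,\sigma(L_1)\rangle$ is primitive. Consider an invariant equivalence relation $\approx$. If it relates two points in different $L_0$-orbits, it is universal. Otherwise, for every $\omega$, the subgroup $K_\omega=\{l\in L_1:l\omega\approx\omega\}$ lies in $L_0$, and the class of $\omega$ is $K_\omega\omega$. Since $K_{l\omega}=lK_\omega l^{-1}$ for $l\in L_1$, the hypothesis forces $K_\omega=1$. This proves the claim.

The group $C_0$ contains an element that exchanges two $L_0$-orbits and fixes everything else. By Jordan's theorem, $\langle C_0,\sigma(L_1)\rangle\ge\operatorname{Alt}(\Omega)$. The $C_0$-conjugates of $\sigma(L_1)$ generate a non-trivial normal subgroup of this group. Hence $J\ge\operatorname{Alt}(\Omega)$.

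Let $O$ be an $L_0$-orbit, and let $f\in L^\Omega$ equal $l$ on $O$ and $1$ elsewhere. Then $f\in C$. Given $\omega\in O$ and $\omega'\notin O$, choose an even permutation $s$ with $sO=(O\setminus\{\omega\})\cup\{\omega'\}$. The element $[f,s]\in J$ equals $l$ at $\omega$, $l^{-1}$ at $\omega'$, and $1$ elsewhere. Commutators of such elements, for two different choices of $\omega'$, generate the factor $L=[L,L]$ at $\omega$. Therefore $J=\Lambda'$. ∎

## 4. The inductive step

**Proposition 3.** *Let $\mathcal M=(\Lambda,p,\pi,\alpha,\beta)$ be a model with group $N$ and exponent $E$. There is an integer $e\ge2$, depending only on $\mathcal M$, with the following property.*

*Let $r\ge0$, and let $m$ be sufficiently large in terms of $\mathcal M$ and $r$. Let $m'\ge m$, and let $q_m,\dots,q_{m'}$ be any positive integers. For $n\le m'$ put $Q_n=\operatorname{lcm}\{q_d:m\le d\le n\}$, with $\operatorname{lcm}\emptyset=1$. Then there is a model $(\Lambda',p',\pi',\alpha',\beta')$, with group $N'$ and exponent $E'$, satisfying the following.*

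**(a)** *$N'$ agrees with $N$ up to width $m/2$, and with $N(\pi')$ up to width $m'$.*

**(b)** *$\operatorname{lcm}(E,Q_{m'})\mid E'\mid eEQ_{m'}$. If $2n\le m'$, every word of width at most $n$ has order dividing $EQ_{2n}$ in $N'$.*

**(c)** *If $m\le n\le m'$, $\delta\mid E$ and $S\subseteq[m,n]$, then some word of length at most $10n$ has order $\operatorname{lcm}(\delta,\ q_d:d\in S)$ in $N'$.*

**(d)** *For $w\in F_{[-r,r]}$ and $1\le k\le r$, there is $g\in N'$ with $\varphi^k(g)=gw$.*

**(e)** *Suppose that $N$ agrees with $N(\pi)$ up to width $2r$. Then every isomorphism between subgroups of the image of $F_{[-r,r]}$ in $N'$ is induced by conjugation in $N'$.*

For Theorem B it is essential that $e$ does not depend on the $q_d$, and that the constant $10$ is absolute. The proof occupies the rest of this section.

### 4.1. Creating new orders

Let $\Lambda^4$ act on $\Lambda\times\Lambda$ by
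$$(g_1,g_2,g_3,g_4)\cdot(x,x')=(g_1xg_2^{-1},\,g_3x'g_4^{-1}).$$
For $q\ge1$, let $V$ be the module of functions $\Lambda\times\Lambda\to\mathbb Z/q$ modulo the constant functions. Let $v\in V$ be the class of the indicator function of $(1,1)$. Let $W$ be the submodule spanned by the elements $gv-v$. Put
$$A_q=W\rtimes\Lambda^4\le V\rtimes\Lambda^4.$$
The exponent of $A_q$ divides $qE$. If $g=(\lambda,1,1,1)$ and $g'=(1,1,\lambda',1)$ with $\lambda,\lambda'\ne1$, then
$$(1-g')(1-g)v\in W\ \text{ has order }q.\tag{2}$$
Indeed, it is represented by a function taking only the values $0,1,-1$, each at least once.

The group $A_q$ is perfect. To see this, send $g$ to the image of $gv-v$ in the abelianisation. This is a homomorphism from the perfect group $\Lambda^4$, so it is trivial.

The group $A_q$ also has trivial centre. A central element must be an invariant element of $W$. If the function $f$ represents it, then $g\mapsto gf-f$ is a homomorphism from $\Lambda^4$ to the constants, so it vanishes. By transitivity, $f$ is constant.

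Fix $h$ with $\alpha_i=\beta_i=\pi_i$ for $|i|>h$, and assume $m>4h$. For $d\in[m,m']$, consider the configurations
$$\eta_d=(\alpha,\pi,\beta\varphi^{-d},\pi\varphi^{-d}),\qquad \eta_d^0=(\pi,\pi,\pi\varphi^{-d},\pi\varphi^{-d})$$
in $\Lambda^4$. Define a configuration $\gamma_d$ in $A_{q_d}$ by setting, for $s\in\{a,b\}$,
$$\gamma_d(s_i)=\begin{cases}v\,\eta_d(s_i)\,v^{-1}&|i|\le h,\\ \eta_d(s_i)&|i|>h.\end{cases}$$
It is a perturbation of $\eta_d^0$. The element $\eta_d(s_i)$ fixes $v$ unless $|i|\le h$ or $|i-d|\le h$. Therefore
$$\gamma_d=\eta_d\ \text{ on }F_{(h,\infty)},\qquad \gamma_d=v\eta_dv^{-1}\ \text{ on }F_{(-\infty,d-h)}.\tag{3}$$
By (M4), $\eta_d(b_i)$ fixes $v$ also for $|i|\le h$. Hence
$$\gamma_d(b_i)=\eta_d(b_i)\quad\text{for all }i.\tag{4}$$

Put $N^+=N(\alpha,\beta,\gamma_m,\dots,\gamma_{m'})$. Every word of width at most $d/2$ lies in one of the two subgroups in (3). For such a word $w$, the element $w^{\gamma_d}(k)$ is therefore conjugate in $V\rtimes\Lambda^4$ to $w^{\eta_d}(k)$, for every $k$. This has two consequences:

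* $N^+$ agrees with $N$ up to width $m/2$;
* if $2n\le m'$, words of width at most $n$ have order dividing $EQ_{2n}$ in $N^+$.

We next prove (c) with $N^+$ in place of $N'$. Fix the following words, which depend only on $\mathcal M$.

* A word $z$ such that $z^\beta=1$ and $z^\alpha$ is supported at $0$, with value $\lambda\ne1$. It exists by (M3).
* For each $\delta\mid E$, a word $x_\delta$ such that $x_\delta^\beta=1$ and $x_\delta^\alpha$ is finitely supported, trivial at $0$, and of order $\delta$. It exists by (M3), since every prime power dividing $E$ is the order of an element of $\Lambda$.
* A shift $y_0$ of $b_0b_p$. By (M4), $y_0^\alpha=y_0^\pi=1$, and $y_0^\beta$ is a non-trivial finitely supported function with values in $\{1,\zeta\}$. We choose the shift so that the least point of its support is $0$.

Let $R$ bound the lengths of these words, and assume $m>4(h+R+r)$.

Let $m\le n\le m'$ and $S\subseteq[m,n]$. The support of $(\varphi^jy_0)^\beta$ has least point $-j$. Decide successively, for $j=n,n-1,\dots,m$, whether to include the factor $\varphi^jy_0$. In this way we obtain a product $y$ with $y^\alpha=y^\pi=1$ and
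$$y^\beta(-d)=\begin{cases}\zeta&d\in S,\\1&d\ge m,\ d\notin S.\end{cases}$$
By (M4), these properties persist if we rewrite $y$ as a product of distinct $b_i$ in increasing order, with $i\in[m-R,n+R]$. The rewritten word lies in $F_{(h,\infty)}$ and has length at most $3(n+R)\le4n$. So $u=x_\delta[z,y]$ has length at most $10n$.

We have $[z,y]^\alpha=[z,y]^\beta=1$. Since $z$ has width at most $d/2$, the function $z^{\gamma_d}$ is supported at $0$. Hence so is $[z,y]^{\gamma_d}$. By (3),
$$\gamma_d(z)=vgv^{-1},\quad\gamma_d(y)=g',\qquad\text{where } g=(\lambda,1,1,1),\quad g'=(1,1,y^\beta(-d),1).$$
As $g$ and $g'$ commute, $\gamma_d([z,y])=(1-g')(1-g)v$. By (2), this has order $q_d$ if $d\in S$, and it is trivial otherwise.

The word $x_\delta$ has order $\delta$ in $N^+$, and $x_\delta^{\gamma_d}(0)=1$ for every $d$. So $x_\delta$ and $[z,y]$ have disjoint supports in every coordinate of $N^+$. Hence $u$ has order $\operatorname{lcm}(\delta,\ q_d:d\in S)$ in $N^+$.

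### 4.2. The new model

Put $P=\Lambda^p$. For a configuration $\xi$ in $\Lambda$, let $\hat\xi=(\xi,\xi\varphi,\dots,\xi\varphi^{p-1})$, a configuration in $P$. Set
$$\bar L=P\times P\times\Lambda,\qquad L=\bar L\times\prod_{d=m}^{m'}A_{q_d}.$$
The group $L$ is perfect and centreless. Take $\Omega$, $\Lambda'$ and $\iota$ from Section 3. Put $e=|\Omega|!$, which depends only on $\mathcal M$. The exponent $E'$ of $\Lambda'$ then satisfies the divisibilities in (b).

Consider four configurations in $L$:
$$\begin{aligned}
\xi_0&=(\hat\pi,\hat\pi,\pi,(\eta^0_d)_d),&\qquad \xi_\alpha&=(\hat\pi,\hat\alpha,\pi,(\eta^0_d)_d),\\
\xi_\beta&=(\hat\pi,\hat\pi,\beta,(\eta^0_d)_d),& \xi_*&=(\hat\pi,\hat\alpha,\beta,(\gamma_d)_d).
\end{aligned}$$
The first is $p$-periodic, and the others are perturbations of it. All four factor through $N^+$, and $N(\xi_*)=N^+$ as quotients of $F$.

Let $L_0=\xi_0(F)$ and $L_1=\xi_\alpha(F)$, so that $L_0\le L_1$. By (M3), projection to the first two coordinates maps $L_1$ onto $P\times P$. It is injective on $L_1$, because the remaining coordinates factor through $\hat\pi$. It takes $L_0$ to the diagonal. Since $P$ is centreless, the diagonal contains no non-trivial normal subgroup of $P\times P$. So Lemma 2(3) applies; let $C$ be as in that lemma.

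Put $\rho=\iota\xi_0$. Let $\mathcal D$ be the finite list of configurations
$$\iota\xi_*,\qquad \iota\xi_\beta,\qquad c(\iota\xi_\alpha)c^{-1}\quad(c\in C).$$
They take values in $\Lambda'$. Each is a perturbation of $\rho$, because $C$ centralises $\rho(F)$. Choose $H$ so that all of them agree with $\rho$ outside $[-H,H]$.

Put $M=10m'$, and choose a multiple $D$ of $p\cdot r!\cdot E'$ with $D>2H+M+p$. To *insert* $\theta\in\mathcal D$ at $s\in D\mathbb Z$ means to replace $\rho_{s+i}$ by $\theta_i$ for $|i|\le H$. A *packet of type $\theta$* consists of $E'$ insertions of $\theta$ at consecutive multiples of $D$.

Let $\kappa=E'|\mathcal D|$ and $p'=4\kappa D$. Define three configurations.

* To obtain $\pi'$, start from $\rho$. Insert one packet of each type, using the positions $D,2D,\dots,\kappa D$. Repeat this with period $p'$.
* To obtain $\alpha'$, add to $\pi'$ a single packet of type $\iota\xi_\alpha$ at the positions $(\kappa+1)D,\dots,(\kappa+E')D$.
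* To obtain $\beta'$, add instead a single packet of type $\iota\xi_\beta$ at those positions.

**This is a model.** Condition (M1) follows from Lemma 2(1), and (M2) is clear.

For (M4), note that every $c(\iota\xi_\alpha)c^{-1}$ agrees with $\rho$ on all the $b_i$. In particular, $\alpha'(b_i)=\pi'(b_i)$. Let $B\le L$ be the product of the copies of $\langle\beta(b_i):i\in\mathbb Z\rangle$ in all the $\Lambda$-coordinates of $L$. This is an elementary abelian 2-group. By (4) and (M4) for $\mathcal M$, every $\beta'(b_i)$ lies in $\iota(B)$. The elements $\beta'(b_i)\pi'(b_i)^{-1}$ take exactly the values $1$ and $\iota(1,1,\zeta,1)$.

For (M3) we use Lemma 1. The image of $\pi'$ contains every $c\,\iota(L_1)c^{-1}$, so $\pi'$ is surjective by Lemma 2(3). The configurations $\xi_\alpha$ and $\xi_\beta$ already differ from $\xi_0$ in $\bar L$, the latter on some $b_i$. Since $\bar L$ acts faithfully on $\Omega$, hypotheses 2 and 3 of Lemma 1 hold.

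For the same reason, $\Delta_p(\pi')$ is non-empty; here $p$ is the old period. This set is $p'$-periodic. Modulo $p'$ it lies in $[0,(\kappa+1)D]$, an arc of length less than $p'/2$. So its $p'$ translates are distinct, which gives hypothesis 1.

**Proof of (a), (b) and (c).** An interval $[k,k+M]$ meets at most one insertion. On such an interval, each of $\pi',\alpha',\beta'$ therefore coincides with a shift of a member of $\mathcal D$. Conversely, every block of $M+1$ consecutive terms of $\iota\xi_*$ occurs in each of $\pi',\alpha',\beta'$.

Hence $N'$, $N(\pi')$ and $N^+$ all agree up to width $M=10m'$. Together with §4.1, this proves (a), (c) and the rest of (b).

### 4.3. The conjugators

**Proof of (d).** For $\xi\in\{\pi',\alpha',\beta'\}$ we solve the equation
$$g(i+k)=g(i)\,w^\xi(i)\qquad(i\in\mathbb Z).\tag{5}$$

First let $g_0$ be any solution with $\rho$ in place of $\xi$. Since $w^\rho$ is $p$-periodic,
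$$g_0(i+pkE')=g_0(i)\big(w^\rho(i)\,w^\rho(i+k)\cdots w^\rho(i+(p-1)k)\big)^{E'}=g_0(i).$$
So $g_0$ is $D$-periodic. Writing $g=\nu g_0$ turns (5) into
$$\nu(i+k)=\nu(i)\mu(i),\qquad\text{where } \mu(i)=g_0(i)\,w^\xi(i)\,w^\rho(i)^{-1}g_0(i)^{-1}.$$

The function $\mu$ is trivial outside the zones $[s-H-r,s+H+r]$ around the insertion positions $s$. These zones are separated by gaps of length at least $k$. On such a zone, $\mu(i)$ depends only on $i-s$ and on the configuration inserted at $s$.

Since $k\mid D$, the ordered product of the $\mu(i)$ along a residue class modulo $k$, taken across a whole packet, is an $E'$-th power. It is therefore trivial. So there is a solution $\nu$ that equals $1$ between packets. Within a packet, it depends only on the type of the packet and the position relative to it.

The resulting solution $g$ for $\pi'$ is $p'$-periodic. The solutions for $\alpha'$ and $\beta'$ differ from it in finitely many places. By (M3) they define an element $g\in N'$, and (5) says that $\varphi^k(g)=gw$.

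**Proof of (e).** By hypothesis, and since $m>4r$, the group $F_{[-r,r]}$ has the same image $K$ in $N(\pi)$, $N$, $N^+$ and $N'$. Let $\chi:K_1\to K_2$ be an isomorphism between subgroups of $K$.

Every shift of $\pi'$, $\alpha'$ or $\beta'$ induces a homomorphism $\varepsilon:K\to\Lambda'$. It has the form $c(\iota\xi\varphi^j)c^{-1}$, with $c\in C$ and $\xi\in\{\xi_*,\xi_\alpha,\xi_\beta\}$. The first coordinate of $\xi\varphi^j$ is $\hat\pi\varphi^j$, which has the same kernel as $F\to N(\pi)$. So $\xi\varphi^j$ embeds $K$ in $L$ as a semiregular subgroup.

By Lemma 2(2), there is $g_\varepsilon\in\Lambda'$ with
$$g_\varepsilon\,\varepsilon(x)\,g_\varepsilon^{-1}=\varepsilon(\chi(x))\qquad(x\in K_1).$$
Fix one such element for each homomorphism $\varepsilon$ that occurs. The shifts of $\alpha'$ and $\beta'$ then give two functions $\mathbb Z\to\Lambda'$. Outside a finite set, both equal the $p'$-periodic function given by the shifts of $\pi'$. By (M3) they form an element of $N'$, and this element induces $\chi$.

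This completes the proof of Proposition 3. ∎

## 5. Towers and the proof of Theorem A

A *tower* is a sequence of models $\mathcal M_0,\mathcal M_1,\dots$ of the following kind. The model $\mathcal M_0$ is the initial model. The model $\mathcal M_{j+1}$ is obtained from $\mathcal M_j$ by Proposition 3, with $r=j$, an interval $[m_j,m_j']$, and some integers $q_d$. Write $\Lambda_j,N_j,E_j,e_j$ for the data of $\mathcal M_j$.

We require $m_j\ge2j+2$. For $j\ge1$ we also require $m_j\ge20m'_{j-1}$, and that some $F_I$, with $I$ an interval of length at most $m_j/2$, contains:

* the finitely many relations expressing (d) and (e) at the previous step, for some choice of words representing the conjugators;
* words representing the subgroup $\Lambda_j\le N_j$ of constant functions.

All these requirements are lower bounds on $m_j$ in terms of earlier data. By (a), the hypothesis of (e) holds at every step $j\ge1$.

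Again by (a), each word is either trivial in $N_j$ for all large $j$, or non-trivial for all large $j$. The eventually trivial words form a $\varphi$-invariant normal subgroup of $F$. We call the quotient $N_\infty$ the *limit* of the tower. It agrees with $N_j$ up to width $m_j/2$.

**Lemma 4.** *We have $N_\infty\cong U$. The group $N_\infty\rtimes\langle t\rangle$ is generated by $a,b,t$. For $k\neq0$, every element of $N_\infty t^k$ is conjugate to $t^k$ by an element of $N_\infty$.*

*Proof.* Each $F_{[-r,r]}$ has the same image in $N_\infty$ as in some $N_j$. So $N_\infty$ is locally finite.

It contains every $\Lambda_j$. These groups contain arbitrarily large alternating groups, so $N_\infty$ contains every finite group. The relations from (e) hold in $N_\infty$, so every isomorphism between finite subgroups is induced by conjugation. Thus $N_\infty\cong U$.

The relations from (d) also hold in $N_\infty$, and $\varphi^k(g)=gw$ gives $g(wt^k)g^{-1}=t^k$. This settles $k>0$. For $k<0$, take inverses. ∎

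Any finitely generated group $N\rtimes\mathbb Z$ with $N$ infinite and locally finite is elementary amenable. It is not virtually nilpotent, since $N$ is not finitely generated. By Chou's theorem it has exponential growth. This applies to all the groups constructed below.

**Proof of Theorem A.** Build a tower with $m_j'=m_j$ and all $q_d=1$. By (b), $E_{j+1}\mid e_jE_j$. The number $e_jE_j$ is known before $m_j$ is chosen, so we may require
$$\psi(n)\ge\tau(e_jE_j)\quad\text{for all } n>m_j/2.$$
Let $G=N_\infty\rtimes\langle t\rangle$. Lemma 4 gives assertion 1.

The ball of radius $n$ meets exactly $2n$ classes outside $N_\infty$. Suppose $m_j/2<n\le m_{j+1}/2$. The elements of $N_\infty$ in this ball have orders dividing $E_{j+1}$. So they lie in at most $\tau(e_jE_j)\le\psi(n)$ classes. This gives assertion 2. ∎

## 6. Proof of Theorem B

The implication (3)⇒(1) is clear.

For (1)⇒(2), the bound $c_G\preceq2^n$ always holds. For the lower bound, we show that an infinite finitely generated elementary amenable group has a finite-index subgroup mapping onto $\mathbb Z$.

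By [Ch], elementary amenable groups are built from finite and abelian groups by extensions and directed unions, so we may use transfinite induction. A finitely generated directed union equals one of its terms. In an extension, apply the inductive hypothesis to the quotient if the quotient is infinite, and to the kernel otherwise.

Passing to a quotient or a finite-index subgroup does not increase conjugacy growth up to equivalence ([Hu, Lemma 1], [BC, §3]). Hence $n\preceq c_G$.

It remains to prove (2)⇒(3). Replacing $f$ by an equivalent function, we may assume $f(n)\le2^n$. A single tower cannot create orders on demand in the long gaps between its intervals. We therefore use two towers whose intervals alternate.

### 6.1. Increasing the exponent gradually

Given a model with constants $E$ and $e$, choose $s\geq1$ such that
$$\prod_{\ell\mid eE}\Big(1+\frac{v_\ell(eE)}{s+1}\Big)\le2.$$
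Here $\ell$ ranges over primes, and $v_\ell$ is the $\ell$-adic valuation.

Define a chain $1=X_0\mid X_1\mid\cdots$ by multiplying by one prime at each step. First treat the primes dividing $eE$ one after another, using each of them $s$ times in succession. Call these steps *slow*, and let $s_0\ge 1$ be their number. After that, use a new prime at every step.

Put $Y_k=\operatorname{lcm}(E,X_k)$. Then
$$\tau(Y_{k+1})\le2\tau(Y_k),\quad\text{with equality for }k\ge s_0;\tag{6}$$
$$\tau(EX_k)\le4\tau(Y_k)\quad\text{for all }k;\tag{7}$$
$$\tau(eEX_k)\le2\tau(Y_k)\quad\text{for }k\ge s_0.\tag{8}$$
These follow prime by prime. In (7) and (8), the primes whose $s$ slow steps are complete together contribute a factor at most $2$. In (7), the prime currently being treated contributes at most another factor $2$.

We use towers in which the $q_d$ on $[m_j,m_j']$ follow the chain attached to $\mathcal M_j$, starting from $X_0$. At each time $d$ there are two options:

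* *wait*, and put $q_d=1$;
* *step* from the current $X_k$ to $X_{k+1}=\ell X_k$, and let $q_d$ be the $\ell$-part of $X_{k+1}$.

Thus $Q_n$ is the term of the chain reached at time $n$. Every prime power greater than $1$ that divides $Q_n$ equals $q_d$ for some $d\le n$. We require that all slow steps be completed by time $m_j'$.

For such a tower define
$$\Theta(n)=\begin{cases}E_0&n<m_0,\\ \operatorname{lcm}(E_j,Q_n)&m_j\le n\le m_j',\\ E_{j+1}&m_j'<n<m_{j+1}.\end{cases}$$
By (b), (6) and (8), the function $\tau(\Theta(n))$ is non-decreasing. It changes only at steps and at the times $m_j'+1$, and each change is by a factor at most $2$.

**Lemma 5.** *Let $o(n)$ be the number of orders in $N_\infty$ of words of length at most $n$. For $n\ge m_0$,*
$$o(n)\le4\tau(\Theta(2n)),\qquad o(10n)\ge\tfrac12\tau(\Theta(n)).$$

*Proof.* Suppose $m_j\le 2n<m_{j+1}$. Words of length at most $n$ have the same orders in $N_\infty$ and $N_{j+1}$. If $2n\le m_j'$, apply (b) and (7). Otherwise these orders divide $E_{j+1}=\Theta(2n)$. This proves the first inequality.

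Suppose $m_j\le n\le m_j'$. Every divisor of $\Theta(n)$ has the form $\operatorname{lcm}(\delta,\ q_d:d\in S)$ with $\delta\mid E_j$ and $S\subseteq[m_j,n]$. By (c), it is the order in $N_{j+1}$ of a word of length at most $10n$. Since $10n\le m_{j+1}/2$, this word has the same order in $N_\infty$. So $o(10n)\ge\tau(\Theta(n))$.

For $m_j'<n<m_{j+1}$, use this bound at $m_j'$ together with $\tau(E_{j+1})\le2\tau(\Theta(m_j'))$. ∎

### 6.2. Two alternating towers

We build two towers of this kind, with functions $\Theta_1$ and $\Theta_2$. Their intervals will alternate and partition a half-line of integers. Put
$$T(n)=\tau(\Theta_1(n))\,\tau(\Theta_2(n)).$$
At time $d$, the tower whose interval contains $d$ follows the rule

> step if $T(d-1)<f(d)$, and wait otherwise.

Start the first interval at a left endpoint that is large enough for the first tower and is at least its number $s_0$. While an interval $[m,\dots]$ lasts, the rule keeps producing steps, because $f\to\infty$. We end the interval at a time $m'$ so large that:

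* all its slow steps are complete, and $m'\ge3m$;
* $m'+1$ is large enough to be the next left endpoint of the other tower, and is at least the number $s_0$ of that tower's current model.

The other tower's current model is already fixed at this point, so these conditions can be met. We then apply Proposition 3 to the interval just completed, and switch to the other tower.

We claim that for all large $n$,
$$T(n)\le8f(n)\qquad\text{and}\qquad T(9n)\ge f(n).\tag{9}$$

For the first inequality, let $d\le n$ be the last time at which a step was taken. At time $d$ there is one step and at most one change of interval. So $T(d)\le4T(d-1)<4f(d)$. Every interval contains a step, so there is at most one change of interval in $(d,n]$. Hence $T(n)\le8f(d)\le8f(n)$.

For the second inequality, there is $n'\in[n,3n]$ such that $[n',3n']$ lies in a single interval $[m,m']$. Indeed, take $n'=n$ if $n$ and $3n$ lie in the same interval. Otherwise take the left endpoint of the interval following the one containing $n$.

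Suppose $T(9n)<f(n)$. Then a step is taken at every time in $[n',3n']$. At most $s_0\le m\le n'$ of these steps are slow. By (6), at least $n'$ of them double $T$. So $T(9n)\ge2^{n'}\ge f(n)$, a contradiction. This proves (9).

Let $N^{(1)}$ and $N^{(2)}$ be the limits of the two towers, and let $o_1,o_2$ be their functions from Lemma 5. Define
$$G=(N^{(1)}\times N^{(2)})\rtimes\langle t\rangle\cong(U\times U)\rtimes\mathbb Z,$$
where $t$ acts by $\varphi$ on each factor. This group is generated by $t$ and the two copies of $a,b$.

By Lemma 4, each non-trivial coset of $N^{(1)}\times N^{(2)}$ is a single conjugacy class. Two elements of $N^{(1)}\times N^{(2)}$ are conjugate exactly when their orders agree in each coordinate. Therefore
$$c_G(n)\le2n+o_1(n)o_2(n),\qquad c_G(2n)\ge o_1(n)o_2(n).$$
By Lemma 5 and (9), for large $n$,
$$c_G(n)\le2n+128f(2n),\qquad c_G(180n)\ge\tfrac14T(9n)\ge\tfrac14f(n).$$
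Since $n\preceq f$, we conclude that $c_G\sim f$. ∎

## 7. Proof of Theorem C

Suppose that $G$ is not virtually nilpotent. Finitely generated virtually nilpotent groups are finitely presented. By Zorn's lemma, we may therefore pass to a quotient that is not virtually nilpotent but all of whose proper quotients are. The hypothesis is inherited by quotients, so $G$ has a non-trivial normal FC-subgroup $A$.

If $G$ has a non-trivial abelian normal subgroup, then $G$ is virtually solvable, and [BC, Theorem 1.1] applies. Assume that it has none. Then $A$ has trivial centre.

A centreless FC-group is a union of finite normal subgroups [Ro, §14.5]. So $A$ has a finite minimal normal subgroup. This subgroup is non-abelian, because the abelian minimal normal subgroups of $A$ generate an abelian characteristic subgroup.

Its $G$-conjugates generate their direct sum $B=\bigoplus_{y\in Y}B_y$. Here $Y$ is a transitive $G$-set on which $B$ acts trivially. The quotient $G/B$ is virtually nilpotent. The set $Y$ is infinite, since otherwise $B$ would be finite and $G$ would be virtually nilpotent.

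Choose a finite-index subgroup $G_0\ge B$ with $G_0/B$ nilpotent, and fix $y\in Y$. The stabiliser of $y$ has infinite index in $G_0$. An infinite-index subgroup of a finitely generated nilpotent group has infinite-index image in the abelianisation. So there is a surjection $\chi:G_0\to\mathbb Z$ that kills this stabiliser. It induces an equivariant map $G_0y\to\mathbb Z$.

Take $g\in G_0$ with $\chi(g)=1$, and take $1\ne x\in B_y$. For $S\subseteq[1,n]$, the element
$$x\prod_{i\in S}g^ixg^{-i}$$
has length $O(n)$. Its support in $Y$ maps to $\{0\}\cup S$. Conjugation in $G_0$ only translates this subset of $\mathbb Z$. So these $2^n$ elements are pairwise non-conjugate in $G_0$, and $2^n\preceq c_{G_0}\preceq c_G$. ∎
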